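\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\MCP}{\mathrm{MCP}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
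\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Failure of rectifiability under the $\MCP$]{Failure of rectifiability under the measure contraction property via rough sub-Riemannian structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Ahlfors regular spaces of non-integer dimension that satisfy the measure contraction property $\MCP(0,N)$. They are non-branching, infinitesimally Hilbertian, and limits of Riemannian manifolds satisfying the same $\MCP(0,N)$. None of their tangent cones is a Carnot group. In a variant of the construction, the dimension changes continuously from point to point. Hence the theorems on rectifiability and constancy of dimension for $\RCD$ spaces have no counterpart for the $\MCP$, even if Carnot groups are admitted as models.

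The examples are rank two sub-Riemannian structures of class $C^1$, obtained from the Engel group by replacing its linear magnetic field with a fractal one. The main tool is a cancellation estimate for the gradient of this field along curves, uniform in position and scale.

As an application, we show that the $\MCP$, which fails for the Engel group, is locally restored by arbitrarily small $C^{1,\alpha}$ perturbations of its frame.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the local structure of spaces satisfying the measure contraction property $\MCP(K,N)$ of Ohta and Sturm \cite{Ohta,Sturm}. Unlike the curvature-dimension condition, this synthetic Ricci lower bound is compatible with sub-Riemannian geometry. It holds for the Heisenberg groups \cite{Juillet}, for ideal Carnot groups \cite{Rifford}, and for Lipschitz Carnot groups and compact analytic structures of step two \cite{BadRif}.

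Borza and Rizzi \cite{BorRiz} discovered that it is nevertheless a real restriction. It fails for the Martinet structure and for the Engel group. Conditionally on the minimizing Sard property, it fails for every smooth structure of rank two in dimension at least four. Rizzi and Zhang \cite{RizZha} then found a smooth counterexample of step two. Thus not every Carnot group is a possible infinitesimal model for the $\MCP$. We address the converse problem: must every infinitesimal model be a Carnot group?

For $\RCD$ spaces the infinitesimal picture is complete. At almost every point the tangent cone is unique and Euclidean \cite{MN}, and its dimension does not depend on the point \cite{BS}; see \cite{CC,CN} for Ricci limits. For the $\MCP$, Euclidean spaces have to be replaced by Carnot groups, and it is natural to ask whether anything else changes.

\begin{question}
Let $(X,\sfd,\mm)$ be a non-branching, infinitesimally Hilbertian $\MCP(K,N)$ space. Are its tangent cones Carnot groups at almost every point? Is their dimension at least an integer, and almost everywhere constant?
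\end{question}

The first two properties hold if tangents are unique, by a theorem of Le Donne \cite{LD}. Uniqueness of tangents is also a hypothesis of the rectifiability theorems of Magnabosco, Mondino and Rossi \cite{MMR}. The known pathologies leave the question untouched. The Ricci limits of Pan and Wei \cite{PW} can have non-integer Hausdorff dimension, but this dimension is carried by a null set. The $\MCP$ spaces of non-constant dimension of Ketterer and Rajala \cite{KR} are built from the $\ell^\infty$ norm and are branching. Spaces of non-integer dimension with a \emph{Poincar\'e inequality} go back to \cite{BP,Laakso}. Closest to our work, Eriksson-Bique and Le Donne \cite{EL} recently found such spaces among non-smooth sub-Riemannian manifolds. The $\MCP$ is a much stronger requirement, since it bounds second derivatives of the distance. To our knowledge, it was not known to hold on any Ahlfors regular space of non-integer dimension.

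We show that all parts of the question have a negative answer.

\subsection{Measure contraction in non-integer dimension}

We denote the Lebesgue measure by $\Leb$.

\begin{theorem}[The $\MCP$ in non-integer dimension]\label{thm:ahlfors}
For every $Q\in(\frac{34}{5},7)\cup(46,\infty)$ there are $n$, $N$ and a proper geodesic distance $\sfd$ on $\R^n$ such that $(\R^n,\sfd,\Leb)$ satisfies the $\MCP(0,N)$, is non-branching and infinitesimally Hilbertian, and
\[
C^{-1}r^Q\le \Leb(B(p,r))\le Cr^Q,\qquad \forall\,p\in\R^n,\ r>0 .
\]
If $Q<7$, one can take $n=4$.
\end{theorem}

The examples have the following form. Let $b:\R^2\to\R^m$ be a continuous map, which we call a \emph{field}. Let $A$ be an $\R^{1+m}$-valued one-form on the plane with $dA=(1,b)\,dx_1\wedge dx_2$. On $\R^2_x\times\R^{1+m}_z$ consider the orthonormal frame
\begin{equation}\label{eq:frame}
X_1=\partial_{x_1}+A_1(x)\cdot\partial_z,\qquad X_2=\partial_{x_2}+A_2(x)\cdot\partial_z .
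\end{equation}
We write $\E_b$ for $\R^{m+3}$ with the associated Carnot--Carath\'eodory distance and the measure $\Leb$. If $m=1$ and $b(x)=x_1$, this is the Engel group, which has Hausdorff dimension $7$ and satisfies no $\MCP$. We take for $b$ a Weierstrass-type function of H\"older exponent $\alpha<1$. The dimension drops to $6+\alpha$, and the $\MCP$ holds. The exponent may even depend on the point.

\begin{theorem}[The $\MCP$ with prescribed local dimension]\label{thm:main}
Let $m\ge1$ and $n=m+3$. Let $\alpha:\R^2\to(\frac45,1)$ be smooth and constant outside a disc. For $p=(x,z)$, set
\[
Q(p):=4+m\big(2+\alpha(x)\big).
\]
There are $N<\infty$ and a field $b$, admitting a frame \eqref{eq:frame} of class $C^1$, such that $\E_b$ is proper, geodesic, has the topology of $\R^n$, and has the following properties.
\begin{enumerate}[(i)]
\item It satisfies the $\MCP(0,N)$. Moreover, for non-empty compact sets $E,F$ and $t\in[0,1]$, the set $Z_t(E,F)$ of $t$-intermediate points satisfies
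\begin{equation}\label{eq:BM}
\Leb(Z_t(E,F))^{1/n}\ge(1-t)^{N/n}\Leb(E)^{1/n}+t^{N/n}\Leb(F)^{1/n}.
\end{equation}
\item It is the pointed measured Gromov--Hausdorff limit of complete Riemannian manifolds with smooth measures, all satisfying the $\MCP(0,N)$.
\item It holds $C^{-1}r^{Q(p)}\le\Leb(B(p,r))\le Cr^{Q(p)}$ for all $p$ and all $r\le1$, and for all $r>0$ if $\alpha$ is constant.
\item It is non-branching and infinitesimally Hilbertian.
\end{enumerate}
\end{theorem}

The four items correspond to Theorems \ref{thm:riem} and \ref{thm:limit} and Propositions \ref{prop:volume}, \ref{prop:nb} and \ref{prop:hilb}. Theorem \ref{thm:ahlfors} is the case of constant $\alpha$, because the intervals $(4+\frac{14}{5}m,\,4+3m)$ with $m\ge15$ cover $(46,\infty)$.

\subsection{Failure of rectifiability and of the constancy of dimension}

The next consequence, proved in Section \ref{sec:tangents}, answers the question above.

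\begin{corollary}[No Carnot tangents]\label{cor:tangents}
In Theorem \ref{thm:main}, every tangent cone of $\E_b$ at $p$ has Hausdorff dimension $Q(p)$. In particular, for $m=1$:
\begin{enumerate}[(i)]
\item no tangent cone, at any point, is bi-Lipschitz equivalent to a Carnot group;
\item at almost every point, the tangent cone is not unique;
\item if $\alpha$ is not constant, the dimension of the tangent cones is not almost everywhere constant.
\end{enumerate}
\end{corollary}

\subsection{Smooth examples}

The same phenomenon occurs at large scales on smooth manifolds. The next statement follows from Theorem \ref{thm:riem} and Proposition \ref{prop:volume}, with $J=0$.

\begin{theorem}[Laplacian comparison with non-integer volume growth]\label{thm:smooth}
For $Q$ and $n$ as in Theorem \ref{thm:ahlfors}, there is a complete Riemannian metric of bounded curvature on $\R^n$ such that, for some $N$ and every point $p$,
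\[
\Delta\,\sfd(p,\cdot)\le\frac{N-1}{\sfd(p,\cdot)}\quad\text{outside the cut locus},\qquad C^{-1}r^Q\le\mathrm{vol}\,B(p,r)\le Cr^Q\quad\forall\, r\ge1 .
\]
\end{theorem}

For non-integer $Q$ such growth is impossible under non-negative Ricci curvature, since an asymptotic cone would be Ahlfors $Q$-regular and would have Euclidean tangents almost everywhere \cite{CC}.

\subsection{Restoring the measure contraction property}

The failure found in \cite{BorRiz} for the Engel group disappears after a small rough perturbation. The following is proved in Section \ref{sec:perturb}.

\begin{theorem}[Rough perturbations satisfy the local $\MCP$]\label{thm:perturb}
Let $m\ge1$ and $\alpha\in(\frac45,1)$. There are $N<\infty$ and a one-form $A'$ of class $C^{1,\alpha}_{\loc}$ with the following property. If $A$ is smooth and as in \eqref{eq:frame}, then for every $\kappa\ne0$ the structure defined by $A+\kappa A'$ satisfies the $\MCP_{\loc}(0,N)$.
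\end{theorem}

The regularity is sharp: for $m=1$, no frame \eqref{eq:frame} of class $C^{1,1}$ will do, see Remark \ref{rmk:sharp}.

\subsection{The strategy}

We follow Rifford's scheme for ideal Carnot groups \cite{Rifford}: bound the second derivatives of the squared distance from above on the unit sphere, and then rescale. There are three obstacles.
\begin{enumerate}[(i)]
\item \emph{Abnormal geodesics.} For $m=1$, level curves of $b$ lift to abnormal curves, which cause the failure of the $\MCP$ in the Engel group. The level sets of our field, and of all its blow-ups, contain no rectifiable arc. This bounds the covectors of minimizing geodesics, by a compactness argument in the spirit of \cite{Agrachev,CanRif}.
\item \emph{Unbounded curvature.} The second variation involves $\nabla b$, which is only a distribution. However, it appears only through its integral along a geodesic. We build $b$ so that such integrals converge along \emph{every} regular curve of class $C^{1,1}$. Gains of regularity by integration along curves are familiar from the theory of rough differential equations \cite{CG,CJ}.
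\item \emph{Uniformity.} The constant $N$ cannot depend on the point or on the scale. Periodic building blocks fail because they resonate with certain lines, and independent random signs fail because of rare bad regions. We use a hierarchical choice of signs, a smooth variant of Kolountzakis' colorings with small discrepancy along segments \cite{Kol}.
\end{enumerate}

\subsection{Closing thoughts}

We have not optimized $N$ or the threshold $\frac45$. Integration along segments gains at most half a derivative, by the lower bound in \cite{Kol}, so we do not expect this mechanism to work for $\alpha<\frac12$. It would be interesting to determine all dimensions of Ahlfors regular $\MCP$ spaces. Our examples say nothing about the rectifiability of spaces satisfying the curvature-dimension condition.

\subsection{Structure of the paper}

Section \ref{sec:prel} collects the general facts on the spaces $\E_b$. The field is constructed in Section \ref{sec:field}, and the second order estimate is proved in Section \ref{sec:second}. We deduce the $\MCP$ in Section \ref{sec:mcp} and study the metric structure of $\E_b$ in Section \ref{sec:metric}. Section \ref{sec:perturb} treats perturbations of smooth structures. The choice of signs is made in Appendix \ref{app:signs}.

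\section{Preliminaries}\label{sec:prel}

The letters $c,C$ denote positive constants that may change from line to line. We write $\D$ for the closed disc of radius $3$ centered at $0\in\R^2$, and $u^\perp=(-u_2,u_1)$. For a field $b$ we put $\hat b=(1,b)$.

\subsection{Measure contraction property}

Our metric measure spaces are proper and geodesic, with a Radon measure of full support. Geodesics are minimizing and have constant speed on $[0,1]$, and $e_t$ is the evaluation at time $t$.

\begin{definition}[Measure contraction property \cite{Ohta}]
The space $(X,\sfd,\mm)$ satisfies the $\MCP(0,N)$ if, for every $o\in X$ and every bounded Borel set $E$ with $\mm(E)>0$, there is a probability measure $\nu$ on geodesics with
\begin{equation}\label{eq:MCP}
(e_0)_\sharp\nu=\delta_o,\qquad (e_1)_\sharp\nu=\frac{\mm|_E}{\mm(E)},\qquad t^N(e_t)_\sharp\nu\le\frac{\mm}{\mm(E)}\quad\forall\,t\in(0,1].
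\end{equation}
It satisfies the $\MCP_{\loc}(0,N)$ if it is covered by open sets $\mathcal O$ such that this holds whenever $o\in\mathcal O$ and $E\subseteq\mathcal O$.
\end{definition}

A space is \emph{non-branching} if two geodesics that agree on a non-trivial initial interval coincide. The Cheeger energy is the $L^2$-relaxation of $\frac12\int(\lip u)^2\,d\mm$ from Lipschitz functions with bounded support, where $\lip u$ is the pointwise Lipschitz constant \cite{AGS}. The space is \emph{infinitesimally Hilbertian} if this energy is a quadratic form.

\begin{lemma}\label{lem:lap}
Consider a complete Riemannian manifold with a smooth measure $\mm$, and put $\Delta=\mathrm{div}_\mm\nabla$ and $f=\frac12\sfd(o,\cdot)^2$. If $\Delta f\le N$ on $B(o,R)\setminus\mathrm{Cut}(o)$, then \eqref{eq:MCP} holds for bounded $E\subseteq B(o,R)$.
\end{lemma}
\begin{proof}
The cut locus is negligible. On its complement, the map sending $q$ to the $t$-intermediate point between $o$ and $q$ is the flow of $-\nabla f$ at time $\log(1/t)$. It is injective, and its Jacobian is at least $t^N$.
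\end{proof}

\subsection{Structures associated with planar fields}

A \emph{potential} of a field $b$ is a continuous one-form $A$ with $dA=\hat b\,dx_1\wedge dx_2$ in the sense of distributions. Horizontal curves are the lifts, by $\dot z=A(\dot\gamma)$, of Lipschitz planar curves $\gamma$, and their length is that of $\gamma$. Two potentials differ by $d\chi$ with $\chi\in C^1$. The map $(x,z)\mapsto(x,z+\chi(x))$ identifies the corresponding frames and preserves $\Leb$, so $\E_b$ depends only on $b$. Unless stated otherwise, we use the radial potential
\[
A=\Big(\int_0^1s\,\hat b(sx)\,ds\Big)(x_1dx_2-x_2dx_1).
\]
If $b\in C^a_{\loc}$ with $0<a<1$, a solution of $\Delta u=\hat b$ on $\R^2$ gives the potential $*du\in C^{1,a}_{\loc}$.

Let $\gamma,w:[0,1]\to\R^2$ be Lipschitz, with $w(0)=0$. By Stokes' formula and mollification,
\begin{equation}\label{eq:flux}
\Fl(\gamma,w):=\int_{\gamma+w}A-\int_\gamma A-\int_{[\gamma(1),\gamma(1)+w(1)]}A=\int_0^1\!\!\int_0^1\hat b(\gamma+sw)\det(w,\dot\gamma+s\dot w)\,d\tau\,ds .
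\end{equation}
The differential of $\Fl(\gamma,\cdot)$ at $0$ is
\[
D_\gamma w:=\int_0^1\hat b(\gamma)\det(w,\dot\gamma)\,d\tau .
\]
We call $w\in C_c^\infty((0,1),\R^2)$ a \emph{test variation}. The map $D_\gamma$ sends test variations onto $\R^{1+m}$, unless $\langle\mu,\hat b(\gamma)\rangle\dot\gamma=0$ almost everywhere for some $\mu\ne0$.

\subsection{Riemannian extensions and rescaling}

Let $b$ be smooth, and let $\cZ:\R^2\to\mathrm{GL}(1+m)$ be smooth. The columns of $\cZ$ define vertical vector fields $Z_0,\dots,Z_m$. The \emph{Riemannian extension} $(b,\cZ)$ is the metric for which $X_1,X_2,Z_0,\dots,Z_m$ are orthonormal. A curve $(\gamma,z)$ satisfies
\[
\dot z=A(\dot\gamma)+\cZ(\gamma)v,\qquad\text{and has squared speed }|\dot\gamma|^2+|v|^2 .
\]
The metric is complete, because $x$ is $1$-Lipschitz and $A,\cZ$ depend only on $x$. The frame is divergence-free for $\Leb$, so that
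\[
\Delta:=\mathrm{div}_\Leb\nabla=X_1^2+X_2^2+Z_0^2+\dots+Z_m^2 .
\]
By Hamilton's equations, the momentum $\lambda\in\R^{1+m}$ conjugate to $z$ is constant along a geodesic, and
\begin{equation}\label{eq:geo}
v=\cZ(\gamma)^T\lambda,\qquad \ddot\gamma=\langle\lambda,\hat b(\gamma)\rangle\dot\gamma^\perp-\big(\langle\lambda,\partial_a\cZ(\gamma)v\rangle\big)_{a=1,2}.
\end{equation}

Fix $p=(x,z_p)$ and $r,\sigma>0$. Introduce coordinates $(y,\zeta)$ by
\[
(y,\zeta)\mapsto(x+ry,\ z_p+L\zeta),\qquad L=r^2\begin{pmatrix}1&0\\ b(x)&\sigma I_m\end{pmatrix},
\]
and divide distances by $r$. We obtain a structure of the same type, with $p$ at the origin and with data
\begin{equation}\label{eq:rescale}
\beta(y)=\frac{b(x+ry)-b(x)}{\sigma},\qquad \tilde\cZ(y)=rL^{-1}\cZ(x+ry).
\end{equation}
The change of coordinates has constant Jacobian $r^{4+2m}\sigma^m$. It preserves the value of $\Delta\big(\frac12\sfd(p,\cdot)^2\big)$. The same rescaling applies to $\E_b$ for continuous $b$, with $\cZ=0$.

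\begin{lemma}[Convergence of distances]\label{lem:conv}
Let $b$ be a field such that the components of $\hat b$ are linearly independent on every disc. Then the distance $\sfd$ of $\E_b$ is proper, geodesic, and induces the topology of $\R^n$. If $b^k\to b$ and $\cZ^k\to0$ locally uniformly, then the distances $\sfd_k$ of $(b^k,\cZ^k)$ converge locally uniformly to $\sfd$. The case $\cZ^k=0$ is allowed.
\end{lemma}
\begin{proof}
The radial potentials $A^k$ converge locally uniformly to $A$. Fix $p=(x,z)$ and $\delta>0$. Take a regular smooth curve $\gamma$ from $x$, of length less than $\delta$, on which the components of $\hat b$ are independent. Then $D_\gamma$ has a linear right inverse $W$ with values in test variations. Choose $\rho>0$ such that, for $|\xi|\le\rho$, the curve $\gamma+W\xi$ has length less than $\delta$ and $|\Fl(\gamma,W\xi)-\xi|\le\rho/4$. For large $k$, the same bound holds for $A^k$, with $\rho/2$ in place of $\rho/4$. By Brouwer's theorem, every vector of norm at most $\rho/2$ is the integral of $A^k$ over a loop at $x$ of length at most $2\delta$. Following such a loop by a short segment, we see that a fixed neighbourhood of $p$ lies within $\sfd_k$-distance $3\delta$ of $p$, for all large $k$. The same is true for $\sfd$.

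Let $p_k\to p$ and $q_k\to q$. Lift with $A^k$ the projection of a horizontal curve from $p$ to $q$, and correct its endpoints as above. This gives $\limsup\sfd_k(p_k,q_k)\le\sfd(p,q)$. Conversely, curves of bounded $\sfd_k$-speed from $p_k$ to $q_k$ subconverge uniformly to a horizontal curve from $p$ to $q$, and length is lower semicontinuous. Hence $\sfd_k(p_k,q_k)\to\sfd(p,q)$.

The same compactness shows that $\sfd$ is geodesic and that $\sfd$-Lipschitz curves are horizontal. Finally, $\sfd$-balls are bounded and shrink to their centers in the Euclidean sense.
\end{proof}

\section{The fractal field}\label{sec:field}

Fix $m$ and $\alpha$ as in Theorem \ref{thm:main}. Let $\alpha=\alpha_\infty$ outside the disc $K$, and put $\alpha_-=\min\alpha$, $\alpha_+=\max\alpha$. Since $\alpha_->\frac45$, we can fix $\theta\in(0,\frac12)$ with
\begin{equation}\label{eq:delta}
\delta:=\frac{\theta}{2+\theta}>1-\alpha_- .
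\end{equation}

\subsection{Cancellation along curves}

The building block is provided by the next lemma, proved in Appendix \ref{app:signs}.

\begin{lemma}[The building block]\label{lem:block}
There is a smooth bounded function $\varphi:\R^2\to\R$, with bounded derivatives of each order and $\varphi(0)=0$, such that:
\begin{enumerate}[(i)]
\item on every segment of length $2$, the function $\varphi$ has a zero and $\max|\varphi|\ge c$;
\item for every segment $I$, it holds $\big|\int_I\nabla\varphi\,ds\big|\le C|I|^{1-\theta}$.
\end{enumerate}
\end{lemma}

For $M\ge2$, let $\cG_M$ be the set of $C^1$ curves $\gamma:[0,1]\to\R^2$ with
\[
|\gamma|\le2,\qquad M^{-1}\le|\dot\gamma|\le2,\qquad \Lip(\dot\gamma)\le M .
\]
This set is compact in $C^1$.

\begin{lemma}\label{lem:curve}
Let $\gamma\in\cG_M$, $\xi\in\R^2$, $\omega\ge1$, and let $g:[0,1]\to\R^2$ have bounded variation. Then
\[
\Big|\int_0^1\nabla\varphi(\xi+\omega\gamma)\cdot g\,d\tau\Big|\le C(M)\,\omega^{-\delta}\big(\|g\|_\infty+\Var g\big).
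\]
\end{lemma}
\begin{proof}
Divide $[0,1]$ into equal intervals whose length $h$ is within a factor $2$ of $\omega^{-(1+\theta)/(2+\theta)}$. On each interval, replace $g$ by its initial value and $\gamma$ by its tangent line at the initial point. The total error is at most $Ch\Var g+CM\omega h^2\|g\|_\infty$. By Lemma \ref{lem:block}(ii), each interval now contributes at most $C(M)h(\omega h)^{-\theta}\|g\|_\infty$. The three quantities $h$, $\omega h^2$ and $(\omega h)^{-\theta}$ are all $O(\omega^{-\delta})$.
\end{proof}

\subsection{Definition of the field}

The oscillation of the field at scale $r$ will be comparable to
\[
\sigma(x,r):=\begin{cases}r^{\alpha(x)}& r\le1,\\ r^{\alpha_\infty}& r\ge1.\end{cases}
\]
Since $r\log(1/r)\le1$, this function satisfies
\begin{gather}
\rho^{\alpha_+}\le\frac{\sigma(x,\rho r)}{\sigma(x,r)}\le\rho^{\alpha_-}\quad(\rho\le1),\qquad c\le\frac{\sigma(x',r)}{\sigma(x,r)}\le C\quad(|x-x'|\le3r),\label{eq:s1}\\
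|\nabla_x\log\sigma|\le C\log^+(1/r)\,\mathbf 1_K,\qquad |\nabla_x^k\sigma|\le Cr^{-k}\sigma\quad(k=1,2).\label{eq:s2}
\end{gather}
Let $\Lambda\ge2$ be a constant to be chosen. Put $\eps_j=\Lambda^{-j}$ and $\eps_\infty=0$. For $j\in\Z$, let $[j]\in\{1,\dots,m\}$ be the residue of $j$ modulo $m$, and let $\mathbf e_1,\dots,\mathbf e_m$ be the standard basis of $\R^m$. For $J\in\N\cup\{\infty\}$, with $0\in\N$, define
\begin{equation}\label{eq:field}
b^J(x):=\sum_{j\in\Z,\ j\le J}\sigma(x,\eps_j)\,\varphi(\Lambda^jx)\,\mathbf e_{[j]},\qquad b:=b^\infty .
\end{equation}
The series converges as $j\to-\infty$ because $\varphi(0)=0$ and $\alpha_\infty<1$. For finite $J$ the field $b^J$ is smooth, and $b^J\to b$ uniformly. We denote by $\beta^J_{x,r}$ the rescaled field \eqref{eq:rescale} of $b^J$, with $\sigma=\sigma(x,r)$.

\begin{proposition}[Uniform estimates]\label{prop:field}
For $\Lambda$ large, there are constants $C_0,C_M\ge1$ such that the following holds on $\D$, for all $x$, $J$ and $r>0$ with $r\ge\eps_J$, and for $\beta=\beta^J_{x,r}$.
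\begin{enumerate}[(a)]
\item $|\beta(y)-\beta(y')|\le C_0|y-y'|^{\alpha_-}$ and $|\beta-\beta^\infty_{x,r}|\le C_0(\eps_J/r)^{\alpha_-}$.
\item If $J<\infty$, then $|\nabla^k\beta|\le C_0(\eps_J/r)^{\alpha_--k}$ for $k=1,2$.
\item If $J<\infty$, then for $\gamma\in\cG_M$ and Lipschitz $\phi:[0,1]\to\R^2$,
\begin{equation}\label{eq:avg}
\Big|\int_0^1\nabla\beta(\gamma)\,\phi\,d\tau\Big|\le C_M\big(\|\phi\|_\infty+\Lip\phi\big).
\end{equation}
\end{enumerate}
Moreover, the closure $\cF$ of $\{\beta^\infty_{x,r}\}_{x,r}$ in $C(\D,\R^m)$ is compact, and:
\begin{enumerate}[(a),start=4]
\item if $\beta\in\cF$, $\mu\in\R^{1+m}\setminus\{0\}$, and $\gamma$ is a Lipschitz curve in $\D$ with $\langle\mu,\hat\beta(\gamma)\rangle\dot\gamma=0$ almost everywhere, then $\gamma$ is constant.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: size of the terms.} Put $\omega_j=r\Lambda^j$. Up to an additive constant, the $j$-th term of $\beta$ is $\varphi_j\mathbf e_{[j]}$, where
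\[
\varphi_j(y)=s_j(y)\,\varphi(\Lambda^jx+\omega_jy),\qquad s_j(y)=\frac{\sigma(x+ry,\eps_j)}{\sigma(x,r)} .
\]
By \eqref{eq:s1} and \eqref{eq:s2}, for $k=0,1,2$ we have on $\D$
\begin{equation}\label{eq:terms}
|\nabla^ks_j|+|\nabla^k\varphi_j|\le\begin{cases}C\omega_j^{k-\alpha_-}&\text{if }\omega_j\ge1,\\ C\omega_j^{k-\alpha_+}&\text{if }\omega_j\le1,\end{cases}
\end{equation}
with $C$ independent of $\Lambda$. Summing geometric series gives (b) and the second part of (a). For the first part of (a), use $k=1$ when $\omega_j\le|y-y'|^{-1}$ and $k=0$ otherwise. Compactness of $\cF$ follows from the Arzel\`a--Ascoli theorem.

\textbf{Step 2: proof of (c).} The gradients of the terms with $\omega_j\le1$ have a bounded sum. Let $\omega_j\ge1$. We claim that
\begin{equation}\label{eq:var}
\int_0^1|\nabla s_j(\gamma)|\,d\tau\le C(M)(1+\log\omega_j)\,\omega_j^{-\alpha_-}.
\end{equation}
By \eqref{eq:s2}, the integrand is at most $Cr\log^+(\omega_j/r)\,\omega_j^{-\alpha_-}$, and it vanishes unless $x+r\gamma\in K$. If $r\le1$, then $r\log^+(\omega_j/r)\le1+\log\omega_j$. If $r\ge1$, then $x+r\gamma$ spends time at most $C(M)/r$ in $K$. Indeed, $[0,1]$ splits into $C(M)$ intervals, on each of which the component of $\gamma$ in some direction increases with speed at least $1/(2M)$. This proves \eqref{eq:var}.

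Write $\nabla\varphi_j=\varphi\nabla s_j+\omega_js_j\nabla\varphi$. We use \eqref{eq:var} for the first summand. For the second, we use Lemma \ref{lem:curve} with $g=s_j(\gamma)\phi$, whose variation is controlled by \eqref{eq:var}. The $j$-th term thus contributes at most
\[
C(M)(1+\log\omega_j)\,\omega_j^{1-\alpha_--\delta}\big(\|\phi\|_\infty+\Lip\phi\big).
\]
This is summable by \eqref{eq:delta}.

\textbf{Step 3: oscillation on segments.} We show that, for $\Lambda$ large, every segment $I$ of length $r$ starting at $x$ satisfies
\begin{equation}\label{eq:osc}
\osc_I\langle\mu',b\rangle\ge c|\mu'|\,\sigma(x,r),\qquad\forall\,\mu'\in\R^m .
\end{equation}
Choose $j$ such that $|\mu'_{[j]}|=\max_i|\mu'_i|$ and $\Lambda^{-m}r<2\eps_j\le r$. Rescale at $(x,\eps_j)$, so that $\omega_l=\Lambda^{l-j}$. On the initial part of $I$ of rescaled length $2$, the term $\varphi_j$ oscillates by at least $c$, by Lemma \ref{lem:block}(i) and \eqref{eq:s1}. By \eqref{eq:terms}, the oscillations of the other terms add up to at most
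\[
C\sum_{k\ge1}\big(\Lambda^{-k\alpha_-}+\Lambda^{-k(1-\alpha_+)}\big).
\]
Here $c$ and $C$ do not depend on $\Lambda$. We fix $\Lambda$ so that this sum is at most $c/2$. Then \eqref{eq:osc} follows, because $\sigma(x,\eps_j)\ge c(\Lambda,m)\sigma(x,r)$.

\textbf{Step 4: proof of (d).} Suppose that $\gamma$ is not constant. On a maximal interval where $\langle\mu,\hat\beta(\gamma)\rangle\ne0$, the curve is constant, so by continuity such an interval would be the whole domain. Hence $\langle\mu,\hat\beta(\gamma)\rangle\equiv0$. Writing $\mu=(\mu_0,\mu')$, we get that $\mu'\ne0$ and that $\langle\mu',\beta\rangle$ is constant along $\gamma$.

Let $y_0$ be a point of $\gamma$ where the derivative exists and is not zero. Given $\kappa\in(0,1)$, there is a segment from $y_0$, of some length $\rho\le1$, all of whose points are within $\kappa\rho$ of $\gamma$. Apply \eqref{eq:osc} and (a) at the point $x+ry_0$ and the scale $r\rho$. For all $x$ and $r$ we find
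\[
\osc_\gamma\langle\mu',\beta^\infty_{x,r}\rangle\ge\big(c-2C_0\kappa^{\alpha_-}\big)|\mu'|\,\frac{\sigma(x+ry_0,r\rho)}{\sigma(x,r)} .
\]
For small $\kappa$, the right hand side is at least $c'\rho|\mu'|$, by \eqref{eq:s1}. This bound passes to the closure $\cF$, a contradiction.
\end{proof}

\section{The second order estimate}\label{sec:second}

We now work at unit scale. All norms in this section are taken on $\D$.

\begin{definition}[Models]
A field $\beta$ is \emph{$\eta$-close} if $\beta(0)=0$, if its H\"older seminorm of exponent $\alpha_-$ is at most $2C_0$, and if it is within uniform distance $\eta$ of $\cF$. A Riemannian extension $(\beta,\cZ)$ is an \emph{$\eta$-model} if $\beta$ is $\eta$-close, satisfies \eqref{eq:avg} with constant $2C_M$ for every $M$, and
\[
\|\cZ\|_\infty+\|\nabla\cZ\|_\infty+\|\cZ\|_\infty\|\nabla^2\cZ\|_\infty\le\eta .
\]
\end{definition}

\subsection{Uniform controllability}

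\begin{lemma}\label{lem:W}
For every $M\ge2$ there are $\eta,C>0$ such that, if $\beta$ is $\eta$-close and $\gamma\in\cG_M$, then $D_\gamma$ has a linear right inverse $W$, with values in test variations, satisfying $\|W\xi\|_{C^2}\le C|\xi|$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:field}(d), a right inverse $W_*$ exists at each point of the compact set $\cF\times\cG_M$. For $(\beta,\gamma)$ near that point in $C^0\times C^1$, the matrix $D_\gamma W_*$ is within $\frac12$ of the identity, and we take $W=W_*(D_\gamma W_*)^{-1}$. Finitely many such neighbourhoods cover a uniform neighbourhood of $\cF\times\cG_M$.
\end{proof}

\begin{lemma}\label{lem:loops}
There is $\eta_1>0$ such that, if $\beta$ is $\eta_1$-close and $|\zeta|\le\eta_1$, then $\zeta$ is the integral of the potential over a loop at $0$ of length at most $\frac12$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:W} to $\gamma(\tau)=(\tau/8,0)$. By \eqref{eq:flux} and the H\"older bound, $|\Fl(\gamma,W\xi)-\xi|\le C|\xi|^{1+\alpha_-}$ for small $\xi$. If $\zeta$ is small, the map $\xi\mapsto\zeta+\xi-\Fl(\gamma,W\xi)$ therefore preserves the ball $\{|\xi|\le2|\zeta|\}$, and has a fixed point $\xi$. The loop follows $\gamma+W\xi$ and returns along $\gamma$.
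\end{proof}

\subsection{Compactness of covectors}

\begin{lemma}\label{lem:lambda}
There are $\eta_2,C_1>0$ such that, in every $\eta_2$-model, each minimizing geodesic of length $1$ from the origin has $|\lambda|\le C_1$.
\end{lemma}
\begin{proof}
Otherwise there are $\frac1k$-models $(\beta_k,\cZ_k)$ and such geodesics $(\gamma_k,\zeta_k)$, with vertical controls $v_k$ and $|\lambda_k|\ge k$. After extraction, $\beta_k\to\beta\in\cF$ and $\gamma_k\to\gamma$ uniformly, $\dot\gamma_k\rightharpoonup\dot\gamma$ weakly, and $\lambda_k/|\lambda_k|\to\mu$.

Divide the second equation in \eqref{eq:geo} by $|\lambda_k|$. The left hand side tends to zero in distributions, since $|\dot\gamma_k|\le1$. The last term is $O(1/k)$, since $|v_k|\le1$. Hence $\langle\mu,\hat\beta(\gamma)\rangle\dot\gamma=0$ almost everywhere. By Proposition \ref{prop:field}(d), $\gamma\equiv0$.

Let $\ell_k(\tau)=\tau\gamma_k(1)$. The endpoint of the geodesic differs from that of the horizontal lift of $\ell_k$ by the vertical vector
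\[
\Fl(\ell_k,\gamma_k-\ell_k)+\int_0^1\cZ_k(\gamma_k)v_k\,d\tau .
\]
This tends to zero, by \eqref{eq:flux} and because $\gamma_k\to0$ uniformly with bounded speed. By Lemma \ref{lem:loops}, the endpoint is at distance at most $\frac12+|\gamma_k(1)|$ from the origin for large $k$. This contradicts minimality.
\end{proof}

\subsection{An upper bound for the Laplacian}

\begin{proposition}[Laplacian bound on the unit sphere]\label{prop:second}
There are $\eta_0,N_0>0$ with the following property. In every $\eta_0$-model, the function $f=\frac12\sfd(0,\cdot)^2$ satisfies $\Delta f(q)\le N_0$ at each point $q\notin\mathrm{Cut}(0)$ with $\sfd(0,q)=1$.
\end{proposition}
\begin{proof}
Consider an $\eta$-model with $\eta\le\min(\eta_2,1)$. Let $\gamma$ be the projection of the geodesic from $0$ to $q$, and let $v$ be its vertical control. By \eqref{eq:geo} and Lemma \ref{lem:lambda},
\[
|v|\le C_1\|\cZ\|_\infty,\qquad|\ddot\gamma|\le C .
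\]
Since $|\dot\gamma|^2+|v|^2=1$, we have $\gamma\in\cG_M$ for a fixed $M$, provided that $\eta$ is small. Decreasing $\eta$, we obtain $W$ from Lemma \ref{lem:W}.

Let $Y$ be one of the $n$ fields of the orthonormal frame, and let $q_t$ be its integral curve through $q$. If $Y=X_a$, let $e$ be the $a$-th coordinate vector and $\zeta_0=0$. If $Y=Z_i$, let $e=0$ and let $\zeta_0$ be the $i$-th column of $\cZ(\gamma(1))$. In both cases $q_t$ is obtained from $q$ by lifting the segment $[\gamma(1),\gamma(1)+te]$ and adding the vertical vector $t\zeta_0$. Note that $|e|,|\zeta_0|\le1$.

For small $(t,\xi)\in\R\times\R^{1+m}$, put
\[
w(\tau)=t\tau e+(W\xi)(\tau),\qquad\text{so that }\|w\|_{C^2}\le C(|t|+|\xi|).
\]
The curve from the origin with projection $\gamma+w$ and vertical control $v$ ends at $q_t$ if and only if
\[
G(t,\xi):=\Fl(\gamma,w)+\int_0^1\big(\cZ(\gamma+w)-\cZ(\gamma)\big)v\,d\tau-t\zeta_0=0 .
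\]
The map $G$ is smooth and $G(0)=0$. Moreover $|\partial_tG(0)|\le C$, and $\partial_\xi G(0)=I+O(\eta)$ has bounded inverse for small $\eta$. By \eqref{eq:flux}, the Hessian of $G$ at $0$ is the quadratic form
\[
\int_0^1\big(\nabla\hat\beta(\gamma)w\big)\det(w,\dot\gamma)\,d\tau+\int_0^1\hat\beta(\gamma)\det(w,\dot w)\,d\tau+\int_0^1\nabla^2\cZ(\gamma)(w,w)\,v\,d\tau .
\]
Each integral is at most $C(|t|+|\xi|)^2$ in norm. For the first, apply \eqref{eq:avg} with $\phi=\det(w,\dot\gamma)\,w$. For the second, $\hat\beta$ is bounded. For the third, $\|\nabla^2\cZ\|_\infty|v|\le C_1\eta$.

By the implicit function theorem, there is a smooth solution $\xi(t)$ of $G=0$ with $\xi(0)=0$ and $|\xi'(0)|+|\xi''(0)|\le C$. Let $w_t$ be the corresponding variation. Then
\[
f(q_t)\le\mathcal E(t):=\frac12\int_0^1\big(|\dot\gamma+\dot w_t|^2+|v|^2\big)\,d\tau ,
\]
with equality at $t=0$. As $f$ is smooth near $q$, we get $Y^2f(q)\le\mathcal E''(0)\le C$. Summing over the frame concludes the proof.
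\end{proof}

\section{The measure contraction property}\label{sec:mcp}

\subsection{The Riemannian approximations}

For $J\in\N$, let $M_J$ be the Riemannian extension $(b^J,\cZ^J)$, where
\begin{equation}\label{eq:ZJ}
\cZ^J(x):=\eps_J\begin{pmatrix}1&0\\ b^J(x)&\sigma(x,\eps_J)I_m\end{pmatrix}.
\end{equation}
We denote its distance by $\sfd_J$ and equip it with $\Leb$. The density of $\Leb$ with respect to the Riemannian volume is $\det\cZ^J$, which is constant if $\alpha$ is constant.

\begin{theorem}[Uniform $\MCP$]\label{thm:riem}
There is $N<\infty$, independent of $J$, such that $\Delta\big(\frac12\sfd_J(p,\cdot)^2\big)\le N$ outside the cut locus of $p$, for every $p\in M_J$. In particular, $(M_J,\Leb)$ satisfies the $\MCP(0,N)$. The sectional curvature of $M_J$ is bounded in absolute value by $C\eps_J^{-2}$.
\end{theorem}
\begin{proof}
Let $p=(x,z)$ and $r\ge\eps_J$. By \eqref{eq:rescale}, the rescaling of $M_J$ at $(x,r)$ has field $\beta=\beta^J_{x,r}$ and
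\begin{equation}\label{eq:Ztilde}
\tilde\cZ=\frac{\eps_J}{r}\begin{pmatrix}1&0\\ \beta&s_JI_m\end{pmatrix}.
\end{equation}
By Proposition \ref{prop:field} and \eqref{eq:terms}, on $\D$ we have
\begin{equation}\label{eq:Zbounds}
|\tilde\cZ|\le C\,\frac{\eps_J}{r},\qquad|\nabla\tilde\cZ|\le C\Big(\frac{\eps_J}{r}\Big)^{\alpha_-},\qquad|\nabla^2\tilde\cZ|\le C\Big(\frac{\eps_J}{r}\Big)^{\alpha_--1}.
\end{equation}
Thus the rescaling is a $C(\eps_J/r)^{\alpha_-}$-model. Fix $R_0\ge1$ such that it is an $\eta_0$-model whenever $r\ge R_0\eps_J$.

\textbf{Large distances.} If $r:=\sfd_J(p,q)\ge R_0\eps_J$, Proposition \ref{prop:second} gives the bound $N_0$ at $q$.

\textbf{Small distances.} Rescale at an arbitrary point with $r=\eps_J$. The non-zero brackets of the rescaled frame are
\[
[X_1,X_2]=Z_0,\qquad[X_a,Z_0]=\sum_{i=1}^m\frac{\partial_a\beta_i}{s_J}\,Z_i,\qquad[X_a,Z_i]=\frac{\partial_as_J}{s_J}\,Z_i\quad(i\ge1).
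\]
Since $s_J(0)=1$, these coefficients and their first derivatives are uniformly bounded at the origin. Hence the sectional curvature of $M_J$ is bounded by $C\eps_J^{-2}$. By \eqref{eq:s2}, $|\nabla\log\det\cZ^J|\le C/\eps_J$. The Laplacian comparison theorem now gives
\[
\Delta\big(\tfrac12\sfd_J(p,\cdot)^2\big)\le n+C\,\sfd_J(p,\cdot)/\eps_J ,
\]
which is at most $n+CR_0$ at the remaining points. The $\MCP$ follows from Lemma \ref{lem:lap}.
\end{proof}

\subsection{Passing to the limit}

We use the following fact \cite[Thm.~9]{BarRiz}, which in the Riemannian case rests on \cite{CMS}: a complete $n$-dimensional Riemannian manifold with a smooth measure satisfies the $\MCP(0,N)$ if and only if it satisfies the Brunn--Minkowski inequality \eqref{eq:BM} for that measure.

\begin{theorem}[The $\MCP$ for the limit]\label{thm:limit}
The distances $\sfd_J$ converge locally uniformly to the distance $\sfd$ of $\E_b$. The space $\E_b$ satisfies the $\MCP(0,N)$ and \eqref{eq:BM}.
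\end{theorem}
\begin{proof}
By \eqref{eq:osc}, the components of $\hat b$ are independent on every disc. Since $\cZ^J\to0$ locally uniformly, Lemma \ref{lem:conv} applies. As all measures equal $\Leb$, this also gives pointed measured Gromov--Hausdorff convergence.

Fix $o$ and $E$, and let $\nu_J$ satisfy \eqref{eq:MCP} on $M_J$. These measures are concentrated on a family of curves that is bounded and equi-Lipschitz in the Euclidean sense. Thus a subsequence converges weakly to a measure $\nu$, which is concentrated on $\sfd$-geodesics. The three conditions in \eqref{eq:MCP} pass to weak limits.

If $E$ and $F$ are compact, the set of their $t$-intermediate points for $\sfd_J$ is eventually contained in any given neighbourhood of the compact set $Z_t(E,F)$. Hence \eqref{eq:BM} passes to the limit too.
\end{proof}

\section{The metric structure of the limit}\label{sec:metric}

\subsection{Volume of balls}

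We write $B_J$ for the balls of $M_J$, and $B_\infty$ for those of $\E_b$.

\begin{proposition}\label{prop:volume}
For all $J\in\N\cup\{\infty\}$, $p=(x,z)$ and $r>0$ with $r\ge\eps_J$,
\[
c\,r^{4+2m}\sigma(x,r)^m\le\Leb(B_J(p,r))\le C\,r^{4+2m}\sigma(x,r)^m .
\]
\end{proposition}
\begin{proof}
After rescaling, we must bound the volume of the unit ball from above and below. Let $\zeta_*(y)$ be the integral of the potential over the segment $[0,y]$. By \eqref{eq:flux} and \eqref{eq:Zbounds}, the unit ball is contained in $\{|y|\le1,\ |\zeta-\zeta_*(y)|\le C\}$.

It also contains $\{|y|<\frac12,\ |\zeta-\zeta_*(y)|\le c\}$, since every vertical vector of norm at most $c$ can be produced at $y=0$ with length at most $\frac12$. If $\eps_J/r$ is small or zero, this is Lemma \ref{lem:loops}. Otherwise, the matrix $\tilde\cZ(0)$ in \eqref{eq:Ztilde} has bounded inverse, by \eqref{eq:s1}, and we move vertically.
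\end{proof}

\subsection{Non-branching}

\begin{proposition}\label{prop:nb}
The space $\E_b$ is non-branching.
\end{proposition}
\begin{proof}
Let $\gamma$ be the projection of a non-constant geodesic. It minimizes the energy among planar curves with the same endpoints and the same value of $\int A$. On finite-dimensional spaces of test variations, $\Fl(\gamma,\cdot)$ is of class $C^1$. Its differential $D_\gamma$ is onto, by Proposition \ref{prop:field}(d). The Lagrange multiplier rule yields, in the arc length parameter,
\begin{equation}\label{eq:EL}
\ddot\gamma=\langle\lambda,\hat b(\gamma)\rangle\dot\gamma^\perp .
\end{equation}
In particular $\gamma\in C^2$. Again by Proposition \ref{prop:field}(d), $\lambda$ is determined by any non-trivial subarc. It remains to prove uniqueness for \eqref{eq:EL}, whose right hand side is not Lipschitz.

Let $\gamma$ and $\gamma+w$ be unit speed solutions with the same $\lambda$, with $\gamma(0)=x$ and $w(0)=\dot w(0)=0$. For small $r$ and all $s\in[0,1]$, the curve $\gamma_s(\tau)=r^{-1}\big((\gamma+sw)(r\tau)-x\big)$ belongs to $\cG_2$. For large $J$, \eqref{eq:avg} gives
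\begin{align*}
\Big|\int_0^r\big(b^J(\gamma+w)-b^J(\gamma)\big)\,dt\Big|&=\sigma(x,r)\Big|\int_0^1\!\!\int_0^1\nabla\beta^J_{x,r}(\gamma_s(\tau))\,w(r\tau)\,d\tau\,ds\Big|\\
&\le C\,r\,\sigma(x,r)\sup_{[0,r]}|\dot w| .
\end{align*}
Letting $J\to\infty$, the same bound holds for $b$. By \eqref{eq:EL}, the angle between the two velocities at time $r$ is at most $|\lambda|$ times this quantity. Hence
\[
|\dot w(r)|\le C|\lambda|\,r\,\sigma(x,r)\sup_{[0,r]}|\dot w|
\]
for all small $r$, which forces $w=0$ near $0$.
\end{proof}

\subsection{Infinitesimal Hilbertianity}

\begin{proposition}\label{prop:hilb}
The Cheeger energy of $\E_b$ is $\frac12\int\big(|X_1u|^2+|X_2u|^2\big)\,d\Leb$, with domain the space $\mathcal W$ of those $u\in L^2$ whose distributional derivatives $X_1u,X_2u$ are in $L^2$.
\end{proposition}
\begin{proof}
The field $b$ is locally H\"older, so we may use a potential of class $C^1$. Write $\nabla_Hu=(X_1u,X_2u)$. For a unit vector $e\in\R^2$, the flow of $e_1X_1+e_2X_2$ preserves $\Leb$ and moves points with unit speed. If $u$ is $\sfd$-Lipschitz, its derivative along this flow exists almost everywhere, equals $e\cdot\nabla_Hu$, and is bounded by $\lip u$. Using a countable dense set of vectors $e$, we get $|\nabla_Hu|\le\lip u$. By lower semicontinuity, the Cheeger energy is at least the stated quadratic form.

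Conversely, $\lip u\le|\nabla_Hu|$ for $u\in C_c^\infty$. Such functions are dense in $\mathcal W$: first cut off with Lipschitz functions of $\sfd(0,\cdot)$, and then mollify, using Friedrichs' lemma \cite{Fri} for the $C^1$ fields $X_1,X_2$. This gives the opposite inequality.
\end{proof}

This completes the proof of Theorem \ref{thm:main}, and with it those of Theorems \ref{thm:ahlfors} and \ref{thm:smooth}.

\subsection{Tangent cones}\label{sec:tangents}

\begin{proof}[Proof of Corollary \ref{cor:tangents}]
Let $r_k\to0$, and fix $R,\rho>0$. If $\sfd(p,q)\le Rr_k$, then $|Q(q)-Q(p)|\le CRr_k$, so that $(\rho r_k)^{Q(q)-Q(p)}\to1$. By Theorem \ref{thm:main}(iii), every limit of $(\R^n,\sfd/r_k,\Leb/r_k^{Q(p)},p)$ is Ahlfors $Q(p)$-regular. Hence each tangent cone at $p$ has Hausdorff dimension $Q(p)$, and (iii) follows.

If $m=1$, then $Q(p)\in(\frac{34}5,7)$, whereas Carnot groups have integer Hausdorff dimension. This proves (i). Finally, in a geodesic space with a doubling measure, at almost every point where the tangent cone is unique, it is a sub-Finsler Carnot group \cite{LD}. Since the $\MCP(0,N)$ implies doubling, (ii) follows from (i).
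\end{proof}

\section{Rough perturbations of smooth structures}\label{sec:perturb}

\begin{proof}[Proof of Theorem \ref{thm:perturb}]
Take $b$ as in \eqref{eq:field}, with $\alpha$ constant. Let $A'\in C^{1,\alpha}_{\loc}$ satisfy $dA'=(0,b)\,dx_1\wedge dx_2$. If $b_0$ is the smooth field of $A$, then $A+\kappa A'$ has field $b_0+\kappa b$. Dividing the last $m$ coordinates by $\kappa$, we reduce to the field $b+g$, with $g=b_0/\kappa$ smooth. By \eqref{eq:osc} and $\alpha<1$, no function $\langle\mu',b\rangle$ with $\mu'\ne0$ is smooth on a disc. Thus Lemma \ref{lem:conv} applies to $b+g$.

Define $M_J$ as in \eqref{eq:ZJ}, with $b^J+g$ in place of $b^J$. Fix a disc $\Omega\subset\R^2$. For $x\in\Omega$ and $r\le1$, the rescaled field is $\beta^J_{x,r}+g_{x,r}$, where
\[
g_{x,r}(y)=r^{-\alpha}\big(g(x+ry)-g(x)\big),\qquad\|g_{x,r}\|_{C^2(\D)}\le C(g,\Omega)\,r^{1-\alpha}.
\]
Choose $r_0=r_0(g,\Omega)$ so that this norm is at most $\min(\eta_0/2,1/10)$ for $r\le r_0$. For $\eps_J\le r\le r_0$, the estimates \eqref{eq:Zbounds} then hold with constants independent of $g$. The rescaling is an $\eta_0$-model as soon as $r\ge R_0\eps_J$, with $R_0$ independent of $g$.

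The proof of Theorem \ref{thm:riem} therefore gives $\Delta\big(\frac12\sfd_J(p,\cdot)^2\big)\le N$ on $B_J(p,r_0)\setminus\mathrm{Cut}(p)$, whenever $\eps_J\le r_0$ and this ball lies over $\Omega$. The constant $N$ does not depend on $g$, $\Omega$ or $J$. By Lemma \ref{lem:lap} and the limiting argument of Theorem \ref{thm:limit}, \eqref{eq:MCP} holds in $\E_{b+g}$ when $o$ and $E$ lie in a sufficiently small neighbourhood of any given point.
\end{proof}

\begin{remark}[Sharpness of the regularity]\label{rmk:sharp}
Let $m=1$, and let $b$ be locally Lipschitz and non-constant on every disc. At some point $x$ it is differentiable with $\nabla b(x)\ne0$. With $\sigma=r$, the rescaled fields \eqref{eq:rescale} converge, as $r\to0$, to a non-zero linear function. By Lemma \ref{lem:conv}, the Engel group is a metric measure tangent of $\E_b$. The $\MCP(K,N)$, global or local, implies the $\MCP(0,N)$ for tangents \cite{Ohta}, and the latter fails for the Engel group \cite{BorRiz}. So $\E_b$ satisfies no $\MCP$, not even locally.
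\end{remark}

\appendix
\section{Signs with small discrepancy}\label{app:signs}

\begin{proof}[Proof of Lemma \ref{lem:block}]
Let $H$ be the hexagon with vertices $\pm(\frac23,\frac13)$, $\pm(\frac13,\frac23)$, $\pm(-\frac13,\frac13)$. Its translates by $\Z^2$ tile the plane. Let $\psi$ be a smooth function that is positive in the interior of $H$ and zero elsewhere. We look for $\varphi=\sum_{i\in\Z^2}\pm\psi(\cdot-i)$.

For any choice of signs, $\varphi$ and its derivatives are bounded, and $|\varphi|$ is periodic. A segment of length $2$ is longer than the diameter of $H$, so it meets the boundary of a tile, where $\varphi=0$. It also meets the interior of a tile, because edges are shorter than $1$ and adjacent edges are not collinear. By periodicity and compactness, (i) holds. It remains to choose the signs.

\textbf{Step 1: finite squares.} Let $T_k=2^{2^k}$, so that $T_{k+1}=T_k^2$, and let $S_k=[-1,T_k]^2$. Define recursively
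\[
\Phi_0=\sum_{i\in\{0,1\}^2}\psi(\cdot-i),\qquad\Phi_{k+1}=\sum_{i\in\{0,\dots,T_k-1\}^2}\pm\,\Phi_k(\cdot-T_ki).
\]
Then $\Phi_k$ is supported in $S_k$, and is a signed sum of the $\psi(\cdot-i)$ with $i\in\{0,\dots,T_k-1\}^2$. Put
\[
E_k:=1+\sup_I|I|^{-1/2}\Big|\int_I\nabla\Phi_k\,ds\Big| ,
\]
where $I$ ranges over all segments. We claim that the signs can be chosen so that
\begin{equation}\label{eq:rec}
E_{k+1}\le C\sqrt{\log T_{k+1}}\;E_k .
\end{equation}
Choose them independently and uniformly at random. For a fixed segment $I$,
\[
\int_I\nabla\Phi_{k+1}\,ds=\sum_i\pm V_i,\qquad\text{with}\qquad|V_i|\le E_k\,|I\cap(S_k+T_ki)|^{1/2}.
\]
Each point belongs to at most four of the squares $S_k+T_ki$, so $\sum_i|V_i|^2\le4E_k^2|I|$. By Hoeffding's inequality, each component of the sum exceeds $uE_k|I|^{1/2}$ in absolute value with probability at most $2e^{-u^2/8}$. There are at most $CT_{k+1}^8$ segments with endpoints in $S_{k+1}\cap T_{k+1}^{-1}\Z^2$. For $u=C\sqrt{\log T_{k+1}}$, some choice of signs is good for all of them.

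A general segment may be assumed to lie in $S_{k+1}$. If its length is at most $1$, the required bound is trivial. Otherwise, moving its endpoints to the nearest grid points changes its length and the integral by at most $C$. This proves \eqref{eq:rec}. It follows that $\log E_k\le C(1+k^2)$, and hence
\[
E_k\le C(\theta)\,T_{k-1}^{1/2-\theta},\qquad\forall\,k\ge1 .
\]

\textbf{Step 2: the whole plane.} Let $T_{k-1}<|I|\le T_k$ and $l\ge k$. The function $\Phi_l$ is a signed sum of translates of $\Phi_k$ by vectors of $T_k\Z^2$, and $I$ meets the supports of a bounded number of them. Therefore
\[
\Big|\int_I\nabla\Phi_l\,ds\Big|\le CE_k|I|^{1/2}\le C|I|^{1-\theta},
\]
with $C$ independent of $k$, $l$ and the position of $I$. For $|I|\le2$ the same bound is trivial. Translate $\Phi_l$ by $-(T_l/2,T_l/2)$, and extract a subsequence along which each sign stabilizes. The limit satisfies (i) and (ii). A last translation gives $\varphi(0)=0$.
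\end{proof}

\end{document}
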